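\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\nul}{\operatorname{Null}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Tri}{\triangle}
\newcommand{\rot}{\mathsf{R}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}

\title{The index and nullity of the Lawson surfaces $\xi_{m-1,k-1}$}
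\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $m\ge k\ge3$ the Lawson surface $\xi_{m-1,k-1}\subset\Sph^3$ has index at most $2mk-5$, and that $\xi_{m-1,m-1}$ has index exactly $2m^2-5$ and nullity $6$. For all but finitely many pairs $(m,k)$ the index is $2mk-1-4\lfloor a^*\rfloor$, where $a^*\ge1$ is a single spectral threshold, and the nullity is $6$ unless $a^*$ is an integer greater than $1$, in which case it is $10$. We determine $a^*$ asymptotically in every regime. In particular the index is $2mk-5$ and the nullity is $6$ when $k$ is large and $m\le3.3k$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The general framework and brief discussion of the results}

Lawson \cite{Lawson} constructed for $m\ge k\ge2$ a closed embedded minimal surface $\xi_{m-1,k-1}\subset\Sph^3$ of genus $(m-1)(k-1)$. For $k=2$ and $m\ge3$ Kapouleas and Wiygul \cite{KW1} showed that the index is $2m+1$ and the nullity is $6$, and they proposed the case $k\ge3$ as the next problem. Karpukhin and Schulz \cite{KS} recently obtained the result for $k=2$ using only half of the symmetries. For $k\ge3$ we know only of estimates. Lower bounds come from nodal domain counts (Choe \cite{Choe}, Kusner and Wang \cite{KuW}) and from harmonic forms (Savo \cite{Savo}). Upper bounds come from comparison with the energy (Ejiri and Micallef \cite{EM}).

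In this article we prove Theorem \ref{Mtheorem}, which concerns all $m\ge k\ge3$. The index never exceeds $2mk-5$. When $m=k$ it equals $2m^2-5$ and the nullity is $6$; for example $\xi_{2,2}$ has index $13$. In general there is a number $a^*=a^*(m,k)\ge1$ such that
\begin{equation}\label{formula}
\ind\xi_{m-1,k-1}=2mk-1-4\lfloor a^*\rfloor,\qquad
\nul\xi_{m-1,k-1}=\begin{cases}10&\text{if }a^*\in\{2,3,\dots\},\\ 6&\text{otherwise,}\end{cases}
\end{equation}
whenever $k=3$ or $m=k$, and for all but finitely many of the other pairs. As $k\to\infty$ we have, uniformly in $m\ge k$,
\begin{equation}\label{asymp}
a^*=(1+o(1))\max\left\{1,\frac{\sqrt{5m^2+k^2}-\sqrt{m^2+k^2}}{2k}\right\}.
\end{equation}
For fixed $k$ the ratio $a^*/m$ tends to a constant $\tau_k\in(0,1)$ given by an explicit variational problem. We expect \eqref{formula} to have no exceptions, but we do not prove this, and our argument does not list the possible ones. We also do not know whether nullity $10$ ever occurs.

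We decompose the second variation according to the $2mk$ characters of a group of rotations, and we let the characters vary continuously. Each character contributes at most $1$ to the index. The set of those which contribute nothing is star-shaped in one system of coordinates and meets each horizontal line in an interval in another. These two facts and one Killing field settle the case $m=k$. The other cases also require an analysis of the limits $m\to\infty$ and $k\to\infty$.

The use of rotational Jacobi fields in Section \ref{S:jacobi}, and the nodal argument there, are adapted from \cite{KW1}. The closest precedent for \eqref{formula} is the work of Wiygul \cite{W} on the quotients of Karcher's six-ended saddle tower in $\R^3$. He used quasiperiodic boundary conditions and a single threshold $\alpha^*$ to obtain the index $6m-4\lfloor m\alpha^*\rfloor-3$. Our limit problem in Section \ref{S:fixed} is that of the tower with $2k$ ends, and we treat it, as he does, by Fourier analysis of a Dirichlet-to-Neumann map.

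\subsection*{Notation and conventions}

We write the points of $\Sph^3\subset\C^2$ as
\[
x=(x_1+ix_2,\,x_3+ix_4)=(\cos t\,e^{i\theta},\,\sin t\,e^{i\varphi}),\qquad 0\le t\le\pi/2,
\]
and we denote the unit coordinate vectors by $e_t,e_\theta,e_\varphi$. Throughout $m\ge k\ge2$ and $m\ge3$. We set
\[
h=\frac\pi{2m},\quad h'=\frac\pi{2k},\quad s=\sin h,\quad c=\cos h,\quad s'=\sin h',\quad c'=\cos h',
\]
and we define $\sigma>0$, $\rho\in(0,\pi/4]$, and $\delta$ by
\[
h=\sigma\sin\rho,\qquad h'=\sigma\cos\rho,\qquad \delta=\sigma\sin\rho\cos\rho .
\]
The Jacobi operator is $\Lcal=\Delta+|A|^2+2$. Area is denoted by $|\cdot|$ and outward unit conormals by $\eta$.

\section{The Lawson surfaces}

\subsection*{Definition and symmetries}

Let $\Omega$ be the tetrahedron $\{|\theta|\le h,\ |\varphi|\le h'\}$, and let $\rot_{jl}$ be the rotation $(\theta,\varphi)\mapsto(\theta+2jh,\varphi+2lh')$.

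\begin{theorem}[Lawson \cite{Lawson}; see also {\cite[3.1, 3.2]{KW2}}]\label{T:lawson}
There is a unique compact connected minimal surface $D\subset\Omega$ bounded by the four edges $\{\theta=\pm h,\ \varphi=\pm h'\}$. It is an embedded disc and has least area among discs with this boundary. The union
\[
M=\xi_{m-1,k-1}:=\bigcup_{j+l\in2\Z}\rot_{jl}D
\]
is a smooth closed embedded minimal surface, invariant under the half-turns about the edges of $D$. Its umbilics lie on the circles $\{t=0\}$ and $\{t=\pi/2\}$.
\end{theorem}

By uniqueness $D$ is invariant under the reflections $\theta\mapsto-\theta$ and $\varphi\mapsto-\varphi$. After uniformization these act as reflections in two perpendicular diameters of the unit disc. Hence
\[
T:=D\cap\{\theta\ge0,\ \varphi\ge0\}
\]
is a triangle with sides $\Gamma_0=\{\theta=h,\varphi=h'\}$, $\Gamma_1\subset\{\theta=0\}$, and $\Gamma_2\subset\{\varphi=0\}$. Its vertices are $\OO=\Gamma_1\cap\Gamma_2$, $\PP=\Gamma_0\cap\Gamma_2$ (where $t=0$), and $\PP'=\Gamma_0\cap\Gamma_1$ (where $t=\pi/2$), with angles $\pi/2$, $h'$, and $h$. Each side is fixed by a symmetry of $M$ and so is a geodesic of $M$. The Gauss--Bonnet theorem gives
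\begin{equation}\label{GB}
\tfrac12\int_T|A|^2=|T|+\tfrac\pi2-h-h'.
\end{equation}

\subsection*{The unit normal along the edge}

Since $D\subset\Omega$, we can choose the unit normal $\nu=(\nu_1,\dots,\nu_4)$ so that on $\Gamma_0$
\[
\eta=\sin\gamma\,e_\theta+\cos\gamma\,e_\varphi,\qquad
\nu=\cos\gamma\,e_\theta-\sin\gamma\,e_\varphi=(-s\cos\gamma,\,c\cos\gamma,\,s'\sin\gamma,\,-c'\sin\gamma)
\]
for a function $\gamma(t)\in[0,\pi/2]$. The tangent plane at a vertex of $D$ contains two edges, so $\gamma(0)=0$ and $\gamma(\pi/2)=\pi/2$. We have $\partial_t\nu=-\dot\gamma\eta$, and so by minimality
\begin{equation}\label{dnu}
\partial_\eta\nu=-\dot\gamma\,e_t\quad\text{on }\Gamma_0 .
\end{equation}
There are no umbilics in the interior of $\Gamma_0$, so $\dot\gamma>0$ there. The normal is equivariant under both reflections of $D$.

\section{Jacobi fields}\label{S:jacobi}

\subsection*{Jacobi fields induced by rotations}

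The functions $J_{ij}:=x_i\nu_j-x_j\nu_i$ satisfy $\Lcal J_{ij}=0$. Such a function is odd in $\theta$ if one of its indices is $2$, and even otherwise. The same holds for $\varphi$ and the index $4$. Note that $J_{12}=\cos t\,\nu\cdot e_\theta$ and $J_{43}=-\sin t\,\nu\cdot e_\varphi$.

\begin{lemma}[Values on the edge]\label{L:edge}
Let $X=\sin t\cos\gamma$ and $Y=\cos t\sin\gamma$. On $\Gamma_0$ we have
\begin{gather*}
J_{12}=\cos t\cos\gamma,\qquad J_{43}=\sin t\sin\gamma,\qquad \partial_\eta J_{12}=\partial_\eta J_{43}=0,\\
J_{13}=sc'X+cs'Y,\quad J_{32}=cc'X-ss'Y,\quad J_{41}=cc'Y-ss'X,\quad J_{42}=cs'X+sc'Y,\\
\partial_\eta J_{13}=-cc'\dot\gamma-ss',\qquad \partial_\eta J_{32}=sc'\dot\gamma-cs'.
\end{gather*}
\end{lemma}

\begin{proof}
Substitute the expression for $\nu$. For the derivatives use $\partial_\eta(x\wedge\nu)=-e_\theta\wedge e_\varphi-\dot\gamma\,x\wedge e_t$, which follows from \eqref{dnu}.
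\end{proof}

\begin{lemma}[Signs]\label{L:signs}
The disc $D$ is strictly stable. We have $J_{12}>0$ on $T\setminus\Gamma_1$ and $J_{43}>0$ on $T\setminus\Gamma_2$. The functions $-\nu_1,\nu_2,\nu_3,-\nu_4$ are nonnegative on $T$.
\end{lemma}

\begin{proof}
$D$ is stable because it minimizes area. If a positive Dirichlet eigenfunction $u$ had eigenvalue $0$, Green's identity would give $\int_{\partial D}J_{13}\,\partial_\eta u=0$. This is impossible, since $J_{13}>0$ and $\partial_\eta u<0$ on the open edges.

The maximum principle therefore holds for $\Lcal$, and for $\Delta+|A|^2$, on $D$ and its subdomains. The latter operator annihilates each $\nu_i$. We apply the principle to $-\nu_1$ and $\nu_3$ on $D$, to $J_{12}$ and $\nu_2$ on $D\cap\{\theta\ge0\}$, and to $J_{43}$ and $-\nu_4$ on $D\cap\{\varphi\ge0\}$. All the boundary values are nonnegative, and strict positivity on $\Gamma_0$ follows from \ref{L:edge}.
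\end{proof}

For $u,v\in H^1(T)$ we define
\[
Q(u,v):=\int_T\nabla u\cdot\nabla v-(|A|^2+2)uv,\qquad Q(u):=Q(u,u),\qquad
\mu(u):=\int_{\Gamma_0}u\,(cc'\,d\gamma+ss'\,dt).
\]
For vector-valued functions $Q$ denotes the sum over the real components. By \ref{L:edge} we have $Q(u,J_{13})=-\mu(u)$ and $\mu(J_{13})>0$.

\begin{lemma}[The form $Q$ on the triangle]\label{L:Q}
The following hold.
\\ (i) $Q$ is positive definite on the functions vanishing on $\Gamma_0$.
\\ (ii) We have $Q(u)=\int_TJ^2|\nabla(u/J)|^2$ in each of the following cases: $u=0$ on $\Gamma_1$ and $J=J_{12}$; $u=0$ on $\Gamma_2$ and $J=J_{43}$; $u=0$ on $\Gamma_1\cup\Gamma_2$ and $J$ is a combination of $J_{12}$ and $J_{43}$ with positive coefficients. In the last case $Q(u)>0$ unless $u=0$.
\\ (iii) $Q$ is positive definite on $\ker\mu$. Consequently $Q(u)\ge-\mu(u)^2/\mu(J_{13})$ for all $u\in H^1(T)$.
\end{lemma}

\begin{proof}
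(i) follows from the strict stability of $D$ by even reflection. (ii) follows by integration by parts and density, since $J$ is positive in the interior and satisfies the Neumann condition on the sides where $u$ is free.

For (iii) suppose that a Neumann eigenfunction $u$ with eigenvalue $\le0$ changes sign. Two of its nodal domains cannot both meet the interiors of all three sides. Indeed these two domains and the exterior of the disc $T$, each joined to the three sides, would give a planar embedding of the graph $K_{3,3}$. So some nodal domain misses the interior of some side. Restricting $u$ to this domain and extending by zero we get $v\ne0$, vanishing on that side, with $Q(v)\le0$. By (i) and (ii) $v$ is a multiple of $J_{12}$ or $J_{43}$, which is absurd because $v$ vanishes on an open set.

The second Neumann eigenvalue is therefore positive. Since $Q(J_{13})<0$, the form is positive definite on the $Q$-orthogonal complement of $J_{13}$, which is $\ker\mu$.
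\end{proof}

\subsection*{Level curves}

Let $t_0:=t(\OO)$.

\begin{lemma}[Level curves and area]\label{L:level}
For $t\in(0,\pi/2)\setminus\{t_0\}$ the level set of $t$ in $T$ is an arc along which $\theta$ and $\varphi$ are strictly monotone. It joins $\Gamma_0$ to $\Gamma_2$ if $t<t_0$, and to $\Gamma_1$ if $t>t_0$. Moreover, with an absolute constant $C$,
\[
|T|\le h+h^2,\qquad |t_0-\rho|\le C\sqrt\sigma\,\sin\rho\cos\rho .
\]
\end{lemma}

\begin{proof}
By \ref{L:signs} we have $\nu\ne\pm e_t$ on $T\setminus\{\OO\}$, so $t$ has no critical point there. Its gradient is tangent to each side, so $t$ is strictly monotone on each side. This gives the description of the level sets. They are tangent to $\nu\times e_t$, so monotonicity also follows from \ref{L:signs}.

The coarea formula now gives
\[
|T|\ge\int_0^{t_0}h'\sin t\,dt+\int_{t_0}^{\pi/2}h\cos t\,dt=h+h'-\sigma\cos(t_0-\rho).
\]
We compare $D$ with the disc formed by the parts $t\le\rho$ of the faces $\theta=\pm h$ of $\Omega$, the parts $t\ge\rho$ of the faces $\varphi=\pm h'$, and the rectangle $\Omega\cap\{t=\rho\}$. This gives $|T|\le h+h'-\sigma+\delta^2$, and both estimates follow.
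\end{proof}

\section{Eigenfunctions with quasiperiodic conditions}

\subsection*{Decomposition by characters}

\begin{definition}[The spaces $\Hcal(\alpha,\beta)$]\label{D:H}
For $(\alpha,\beta)\in\R^2$ let $\Hcal(\alpha,\beta)$ consist of the $U=(u_1,u_2,u_3,u_4)\in H^1(T;\R^4)$ such that $u_2=u_4=0$ on $\Gamma_1$, $u_3=u_4=0$ on $\Gamma_2$, and
\begin{equation}\label{bc}
(u_1\pm u_4)\cos(\alpha\pm\beta)=(u_2\pm u_3)\sin(\alpha\pm\beta)\quad\text{on }\Gamma_0
\end{equation}
for both choices of sign. Let $\ind(\alpha,\beta)$ and $\nul(\alpha,\beta)$ be the index and nullity of $Q$ on this space. We call $(\alpha,\beta)$ \emph{stable} if $\ind(\alpha,\beta)=0$, \emph{unstable} otherwise, and \emph{degenerate} if $\nul(\alpha,\beta)>0$.
\end{definition}

The index and nullity are unchanged under $\alpha\mapsto-\alpha$ and under $\beta\mapsto-\beta$ (change the signs of $u_2,u_4$ or of $u_3,u_4$). They are also unchanged under translation by $(\pi/2,\pm\pi/2)$. In particular they are invariant under
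\begin{equation}\label{sym}
(\alpha,\beta)\mapsto(\pi/2-\alpha,\pi/2-\beta).
\end{equation}

\begin{lemma}[Decomposition]\label{L:dec}
$\ind M=\frac12\sum\ind(ah,bh')$, where the sum is over $a\in\Z/2m\Z$ and $b\in\Z/2k\Z$. The same formula holds for the nullity.
\end{lemma}

\begin{proof}
The $\rot_{jl}$ with $j+l$ even form an abelian group of order $2mk$, which acts on normal fields and preserves the second variation. Its characters are $\rot_{jl}\mapsto e^{2i(j\alpha+l\beta)}$ with $(\alpha,\beta)=(ah,bh')$, and each occurs twice in the sum. Consider the complex normal fields whose restriction to each $\rot_{jl}D$ is $e^{2i(j\alpha+l\beta)}$ times the image of their restriction $u\nu$ to $D$. These make up one isotypic component.

The rotation $\rot_{1,\pm1}$ is the composition of $(\theta,\varphi)\mapsto(-\theta,-\varphi)$, which preserves $D$ and $\nu$, with the half-turn about an edge, which reverses $\nu$. So the field is of class $H^1$ exactly when $u\in H^1(D)$ and
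\[
u(t,h,\pm h')=-e^{2i(\alpha\pm\beta)}u(t,-h,\mp h').
\]
Write $u=u_1-iu_2-iu_3+u_4$, where $u_1$ is even in $\theta$ and $\varphi$, $u_2$ is odd in $\theta$ only, $u_3$ is odd in $\varphi$ only, and $u_4$ is odd in both. The conditions become \eqref{bc}, which has real coefficients, and the second variation becomes a positive multiple of $Q(U)$.
\end{proof}

\begin{lemma}[The contribution of one character]\label{L:one}
The following hold.
\\ (i) $\ind(0,0)=0$ and $\nul(0,0)=2$.
\\ (ii) At every point of $[0,\pi/2]^2$ other than $(0,0)$ and $(\pi/2,\pi/2)$ we have $\ind+\nul\le1$.
\\ (iii) Apart from these two points, the boundary of $[0,\pi/2]^2$ is unstable.
\\ (iv) $(h,h')$ is degenerate, hence stable, with kernel spanned by $(J_{13},J_{32},J_{41},J_{42})$.
\\ (v) The unstable set is open.
\end{lemma}

\begin{proof}
Suppose $U\in\Hcal(\alpha,\beta)$ and $\mu(u_1)=0$. By \ref{L:Q} we have $Q(U)\ge0$, with equality only if $U=(0,\lambda J_{12},\lambda'J_{43},0)$. The traces of $J_{12}$ and $J_{43}$ on $\Gamma_0$ are linearly independent, so \eqref{bc} then forces $U=0$ unless $\sin(\alpha+\beta)=\sin(\alpha-\beta)=0$. This proves (ii). It also proves (i), since at $(0,0)$ condition \eqref{bc} says $u_1=u_4=0$ on $\Gamma_0$.

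We have $Q(J_{12})=0$, and $\partial_\eta J_{12}<0$ in the interior of $\Gamma_1$ by the Hopf lemma. Perturbing $J_{12}$ near $\Gamma_1$ we obtain $v$ with $Q(v)<0$ and $v=J_{12}$ on $\Gamma_0$. Then $(v\sin\alpha,J_{12}\cos\alpha,0,0)$ shows that $(\alpha,0)$ is unstable for $0<\alpha\le\pi/2$. The points $(0,\beta)$ are treated with $J_{43}$, and \eqref{sym} gives the rest of (iii).

The function $J_{13}-iJ_{32}-iJ_{41}+J_{42}$ equals $(x_1+ix_2)(\nu_3+i\nu_4)-(x_3+ix_4)(\nu_1+i\nu_2)$. It is therefore a Jacobi field on $M$ belonging to the character $(h,h')$, and it is nonzero by \ref{L:edge}. This gives (iv).

For (v), truncating $|U|$ and using logarithmic cutoffs shows that the elements vanishing near the vertices are dense in $\Hcal(\alpha,\beta)$. Condition \eqref{bc} confines $U$ to a plane in $\R^4$ which depends continuously on $(\alpha,\beta)$. An element vanishing near the vertices can be made admissible for nearby parameters by applying a small rotation near $\Gamma_0$ and cutting the rotation off before $\Gamma_1\cup\Gamma_2$.
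\end{proof}

\begin{cor}[Counting formula]\label{C:count}
Among the points $(ah,bh')$ with integers $1\le a\le m-1$ and $1\le b\le k-1$, let $n_s$ be stable and $n_d\le n_s$ be degenerate. Then
\[
\ind M=2mk-1-2n_s,\qquad \nul M=2+2n_d .
\]
\end{cor}

\begin{proof}
Each of these points accounts for four terms $(\pm a,\pm b)$ in \ref{L:dec}, that is for two characters. By \ref{L:one} every remaining nontrivial character has index $1$ and nullity $0$.
\end{proof}

\subsection*{The shape of the stable set}

The equations $p\pm q=\tan(\alpha\pm\beta)$ define a homeomorphism from the triangle $\{\alpha,\beta>0,\ \alpha+\beta<\pi/2\}$ onto the quadrant $\{p,q>0\}$. In these coordinates \eqref{bc} reads
\begin{equation}\label{bcpq}
u_1=pu_2+qu_3,\qquad u_4=qu_2+pu_3\qquad\text{on }\Gamma_0 .
\end{equation}

\begin{lemma}[Monotonicity along rays]\label{L:ray}
The following hold.
\\ (i) If $(p,q)$ is unstable, then so is $(\lambda p,\lambda q)$ for every $\lambda\ge1$.
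\\ (ii) If $(\alpha,\alpha)$ is unstable for some $\alpha\in(0,\pi/4]$, then every point of the line $\alpha+\beta=\pi/2$ is unstable.
\end{lemma}

\begin{proof}
If $Q(U)<0$, then $Q(u_1)+Q(u_4)<0$, because $Q(u_2),Q(u_3)\ge0$. For (i) use the test function $(\lambda u_1,u_2,u_3,\lambda u_4)$. In (ii) we have $u_1=u_4$ on $\Gamma_0$, so $(u_1,0,0,u_4)$ is admissible whenever $\cos(\alpha+\beta)=0$.
\end{proof}

For $\beta\in(0,\pi/2)$ let $\Kcal_\beta$ be the space of pairs $(v,w)\in H^1(T;\C)^2$ such that
\[
v\in ie^{i\beta}\R\text{ and }w\in e^{i\beta}\R\text{ on }\Gamma_0,\qquad v=w\text{ on }\Gamma_1,\qquad v,w\in\R\text{ on }\Gamma_2 .
\]

\begin{lemma}[Convexity along horizontal lines]\label{L:line}
Fix $\beta\in(0,\pi/2)$.
\\ (i) For $\alpha\in(0,\pi/2)$ the form $Q$ on $\Hcal(\alpha,\beta)$ is isomorphic to $Q(v)+\tan^2\!\alpha\;Q(w)$ on $\Kcal_\beta$.
\\ (ii) The $\alpha\in(0,\pi/2)$ for which $(\alpha,\beta)$ is stable form a compact interval, possibly empty. The degenerate points are exactly its endpoints.
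\end{lemma}

\begin{proof}
On $\Gamma_0$ write $u_1\pm u_4=(f\pm g)\sin(\alpha\pm\beta)$ and $u_2\pm u_3=(f\pm g)\cos(\alpha\pm\beta)$, where $f,g$ are arbitrary real functions. Define
\[
v=(u_1-iu_3)\cos\alpha-(u_2+iu_4)\sin\alpha,\qquad
w\tan\alpha=(u_1-iu_3)\sin\alpha+(u_2+iu_4)\cos\alpha .
\]
Then $v=-ige^{i\beta}$ and $w\tan\alpha=fe^{i\beta}$ on $\Gamma_0$. The conditions on $\Gamma_1$ and $\Gamma_2$ also correspond, and (i) follows.

The form in (i) is affine in $\tan^2\alpha$, so the stable set is an interval. It is compact by \ref{L:one}.iii,v. At a stable nondegenerate point the form is coercive, so such a point is interior to the interval.

Conversely, let $(v,w)\neq0$ be in the kernel at an interior point. Its value is a nonnegative affine function of $\tan^2\alpha$ on the interval and vanishes at that point, so it vanishes on the whole interval. Then $(v,w)$ is in the kernel for two values of $\alpha$, and so for all of them. By \ref{L:one}.ii the whole line would be stable, contradicting compactness. Finally, unstable points are nondegenerate by \ref{L:one}.ii.
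\end{proof}

\begin{definition}[The threshold]\label{D:a}
$a^*=a^*(m,k)$ is the largest real $a<m$ such that $(ah,h')$ is stable. By \ref{L:one}.iv and \ref{L:line} it exists and $a^*\ge1$.
\end{definition}

\begin{remark}[The case $k=2$]
If $k=2$, then $(h,h')$ and $((m-1)h,h')$ are both degenerate by \eqref{sym}. So $n_s=m-1$ and $n_d=2$, and \ref{C:count} gives the index $2m+1$ and nullity $6$ found in \cite{KW1}.
\end{remark}

\begin{prop}[Reduction to one line]\label{P:red}
Let $k\ge3$. Then $\ind M\le2mk-1-4\lfloor a^*\rfloor$. Moreover \eqref{formula} holds if $k=3$. It also holds if $k\ge4$ and $(\alpha,2h')$ is unstable for $\alpha=2h'$ and for all $\alpha\in(0,\pi/2-2h')$.
\end{prop}

\begin{proof}
By \ref{L:line} and \eqref{sym} each of the two lines $b=1$ and $b=k-1$ contributes $\lfloor a^*\rfloor$ to $n_s$. Each contributes $2$ to $n_d$ if $a^*\in\{2,3,\dots\}$, and $1$ otherwise. By \ref{C:count} it remains to show, under the last hypothesis, that every $(\alpha,\beta)\in(0,\pi/2)^2$ with $2h'\le\beta\le\pi/2-2h'$ is unstable.

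By \eqref{sym} we may assume $\alpha+\beta\le\pi/2$. If equality holds we use \ref{L:ray}.ii. Otherwise the segment from the origin to the point, in the $(p,q)$-plane, meets the curve $\beta=2h'$, and we use \ref{L:ray}.i.
\end{proof}

\subsection*{The case $m=k$}

\begin{prop}\label{P:diag}
If $m=k\ge3$, then $a^*=1$ and $n_s=n_d=2$.
\end{prop}

\begin{proof}
The point $(h,h)$ has coordinates $p=q=p_0$ for some $p_0>0$. Let $U$ be the kernel element in \ref{L:one}.iv. By \ref{L:edge} the traces of $u_2$ and $u_3$ on $\Gamma_0$ vanish at both ends, and their sum $(X+Y)\cos2h$ is not zero. So $Q(u_2)+Q(u_3)>0$ by \ref{L:Q}.ii. Choose Lipschitz functions $v_2,v_3$ with these traces which vanish on $\Gamma_1\cup\Gamma_2$. Then
\[
(u_1+p'v_2+q'v_3,\ u_2,\ u_3,\ u_4+q'v_2+p'v_3)
\]
is admissible at $(p_0+p',p_0+q')$. On it $Q$ equals $C_1p'+C_2q'+O(p'^2+q'^2)$, where
\[
C_1=2\int_{\Gamma_0}(u_2\,\partial_\eta u_1+u_3\,\partial_\eta u_4),\qquad
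C_2=2\int_{\Gamma_0}(u_3\,\partial_\eta u_1+u_2\,\partial_\eta u_4).
\]
The exchange of the two factors of $\C^2$ preserves $T$ and reverses $\nu$. It preserves $u_1$ and $u_4$ and exchanges $u_2$ with $u_3$, so $C_1=C_2$. By \eqref{bcpq} and $Q(U)=0$ we have
\[
p_0(C_1+C_2)=2\big(Q(u_1)+Q(u_4)\big)=-2\big(Q(u_2)+Q(u_3)\big)<0 .
\]
Since $p+q=\tan(\alpha+\beta)$, the points $(\alpha,h)$ and $(\alpha,\alpha)$ are unstable for $\alpha$ slightly larger than $h$.

By \ref{L:line} we conclude that $a^*=1$. By \ref{L:ray} the diagonal is unstable for $h<\alpha\le\pi/4$, and so is the line $\alpha+\beta=\pi/2$. Suppose now that $\alpha>\beta\ge h$ and $\alpha+\beta<\pi/2$. The segment from the origin to this point in the $(p,q)$-plane meets the curve $\beta=h$ at a point with $\alpha>h$, so our point is unstable. The symmetries \eqref{sym} and $\alpha\leftrightarrow\beta$ leave only $(a,b)=(1,1)$ and $(m-1,m-1)$.
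\end{proof}

\section{The limit $m\to\infty$ with $k$ fixed}\label{S:fixed}

\subsection*{The Gauss image}

In this section $k\ge3$ is fixed and $\kappa:=1-1/k$. Let $\Tri$ be the spherical triangle
\[
\Tri:=\{(0,\ \cos r,\ \sin r\cos\kappa\psi,\ -\sin r\sin\kappa\psi):0\le r,\psi\le\pi/2\},
\]
which has area $\pi/2-h'$. We call its sides $\psi=\pi/2$, $r=\pi/2$, and $\psi=0$ again $\Gamma_0$, $\Gamma_1$, and $\Gamma_2$. We identify $T$ with $\Tri$ by the conformal map which matches the sides. Then
\[
Q(u)=\int_\Tri|\nabla u|^2-Vu^2,\qquad V=|dx|^2+|d\nu|^2,
\]
with all norms taken in the metric of $\Tri$. Let $Q_\Tri$ be the same form with $2$ in place of $V$, and let $\varrho$ be the distance in $\Tri$ to the endpoints of $\Gamma_0$.

\begin{lemma}[Convergence of the potential]\label{L:pot}
As $m\to\infty$ we have $\sup\varrho^2|V-2|\to0$. For each $\beta\in(0,\pi/2)$ the forms $Q(v)$ and $Q(w)$ converge to $Q_\Tri(v)$ and $Q_\Tri(w)$, uniformly on bounded subsets of $\Kcal_\beta$.
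\end{lemma}

\begin{proof}
The map $\nu$ is a branched conformal minimal immersion into $\Sph^3$ \cite{Lawson}. Its area on $T$ is $\frac12\int_T|A|^2$, which tends to $|\Tri|$ by \eqref{GB} and \ref{L:level}. Also $|T|\to0$.

We first show that $\nu_1\to0$ uniformly. Green's identity for $J_{12}$ and $J_{32}$, together with \ref{L:edge}, gives $cs'\int_{\Gamma_0}\cos t\cos\gamma\,dt=sc'\int_{\Gamma_0}\cos t\cos\gamma\,d\gamma=O(h)$. By \ref{L:signs} and \eqref{dnu} we then have
\[
\int_T|A|^2|\nu_1|=\int_{\Gamma_0}\partial_\eta\nu_1=c\int_{\Gamma_0}\sin t\,d\gamma=c\int_0^{\pi/2}\big(\tfrac\pi2-\gamma\big)\cos t\,dt=O(h).
\]
Since $|\nu_1|\le s$ on $\partial D$, the monotonicity formula for the minimal surface $\nu(D)$ gives the claim.

Define $G:T\to\Tri$ by normalizing $(0,\nu_2,\nu_3,\nu_4)$, which lies in an octant by \ref{L:signs}, and then replacing $\psi$ by $\min\{\psi,\pi/2\}$. Then $|dG|\le(1+o(1))|d\nu|$. The map $G$ takes each side into the corresponding side, and so it is onto.

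The energy of $\nu$ cannot concentrate at a point. Indeed, by the Courant--Lebesgue lemma any sufficiently small neighborhood of a point is enclosed by a small circle or arc whose image under $G$ is short, uniformly in $m$. We may redefine $G$ inside this curve so that it has small image there and still respects the sides. The new map is onto, so the part outside the curve already covers almost all of $\Tri$. That part thus carries almost all of the area of $\nu$.

The maps $x$ and $\nu$ are harmonic, and they extend across the sides by the symmetries of $M$. The small energy estimate \cite{SU} therefore applies, in logarithmic coordinates near the endpoints of $\Gamma_0$. It shows that $\varrho^2V$ is uniformly small near these two points. Away from them it shows that $dx\to0$ and that $\nu$ subconverges smoothly. The limit is a conformal map into $\{\nu_1=0\}$ which has area $|\Tri|$, covers almost all of $\Tri$, and respects the sides. It is thus a conformal automorphism of $\Tri$ preserving each side, that is the identity. This proves the first assertion.

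At either endpoint of $\Gamma_0$, no nonzero constant pair satisfies the conditions defining $\Kcal_\beta$ on both adjacent sides. The Poincar\'e inequality on small arcs about these points gives $\int\varrho^{-2}(|v|^2+|w|^2)\le C\|(v,w)\|_{H^1}^2$, and the second assertion follows.
\end{proof}

\subsection*{The limit problem}

Let $z:=2\beta/\pi\in(0,1)$. For $(v,w)\in\Kcal_\beta$ let $g(\psi)$ be the common trace on $\Gamma_1$, extended by $g(-\psi)=\overline{g(\psi)}$. The numbers $\hat g(\omega):=\int_{-\pi/2}^{\pi/2}ge^{-i\omega\psi}d\psi$ are real. The boundary conditions on $\Gamma_0$ and $\Gamma_2$ say that $v$ expands in the modes $e^{i\omega\psi}$ with $\omega\in z-1+2\Z$, and $w$ in those with $\omega\in z+2\Z$.

With $n=|\omega|/\kappa$, the function $e^{i\omega\psi}\tan^n(r/2)\,(n+\cos r)/n$ is annihilated by $\Delta+2$. At $r=\pi/2$ its radial factor has value $1$ and derivative $n-1/n$. The form $Q_\Tri$ is positive definite on the elements of $\Kcal_\beta$ vanishing on $\Gamma_1$, since the first Dirichlet eigenfunction $\cos r$ has eigenvalue $0$ and is not among these modes. Hence, for given $g$, the least values of $2\pi Q_\Tri(v)$ and $2\pi Q_\Tri(w)$ are
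\begin{equation}\label{F}
F_0(g):=\sum_{\omega\in z-1+2\Z}\Big(|\omega|-\frac{\kappa^2}{|\omega|}\Big)\hat g(\omega)^2,\qquad
F_1(g):=\sum_{\omega\in z+2\Z}\Big(|\omega|-\frac{\kappa^2}{|\omega|}\Big)\hat g(\omega)^2 .
\end{equation}
A function $g$ occurs as a trace exactly when both sums are finite, and we then call it \emph{admissible}.

\begin{prop}[The line $b=2$]\label{P:b2}
For each $k\ge4$, \eqref{formula} holds for all sufficiently large $m$.
\end{prop}

\begin{proof}
Let $z=2/k$, so that $\kappa=1-z/2$. It suffices to find an admissible $g$ with $F_0(g)<0$ and $F_1(g)\le0$. Indeed \ref{L:pot} and \ref{L:line}.i then show, for large $m$, that $(\alpha,2h')$ is unstable for all $\alpha\in(0,\pi/2-2h']$, and \ref{P:red} applies.

Let $g=e^{i(z-1)\psi}\cos^\lambda\psi$ with $\lambda>0$, and let $c_j=c_{-j}=\hat g(z-1+j)$. Integration by parts gives $(\lambda+j+2)c_{j+2}=(\lambda-j)c_j$. It follows that $c_j=O(j^{-1-\lambda})$ and
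\[
4\lambda jc_j^2=(\lambda+j)^2c_j^2-(\lambda+j+2)^2c_{j+2}^2 .
\]
For $j\ge1$ we have $|z-1+j|+|z-1-j|=2j$, so the positive parts of \eqref{F} telescope. Keeping only the negative terms with $j=0,2$ and $j=\pm1$, we obtain
\[
F_0\le c_0^2\Big(1-z+\frac\lambda2-\frac{\kappa^2}{1-z}\Big)-\frac{\kappa^2c_2^2}{1+z},\qquad
F_1\le c_1^2\Big(\frac{(1+\lambda)^2}{2\lambda}-\frac1z+\frac12\Big).
\]
For $k\ge6$ take $\lambda=2z$. The two brackets are $1-\kappa^2/(1-z)$ and $z+\frac32-\frac3{4z}$, and both are negative. For $k=5$ take $\lambda=1$. Then $F_1\le0$ and $c_2=c_0/3$, so $F_0\le c_0^2(\frac1{30}-\frac{16}{315})<0$.

For $k=4$ take instead $g=\cos\psi$. In both sums $|\omega|$ runs through $\frac12,\frac32,\dots$ and $\hat g(\omega)^2=2/(1-\omega^2)^2$. Since $4\omega/(1-\omega^2)^2=(\omega-1)^{-2}-(\omega+1)^{-2}$, the positive part of each sum is $4$. The negative term with $|\omega|=\frac12$ alone is $-4$, so $F_0=F_1<0$.
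\end{proof}

\begin{prop}[The line $b=1$]\label{P:tau}
Let $k\ge3$ and $z=1/k$. Then
\begin{equation}\label{tau}
\tan^2\frac{\pi\tau_k}2:=\inf\left\{\frac{F_0(g)}{-F_1(g)}:g\text{ admissible},\ F_1(g)<0\right\}
\end{equation}
defines a number $\tau_k\in(0,1)$, and $a^*/m\to\tau_k$ as $m\to\infty$.
\end{prop}

\begin{proof}
All the coefficients in $F_0$ are positive, except that of $\omega=-\kappa$, which vanishes. All those in $F_1$ are positive, except that of $\omega=z$, which is negative. Approximating $e^{iz\psi}$ by functions vanishing near $\pm\pi/2$ shows that the infimum is finite.

The function $e^{-i\kappa\psi}$ is not admissible, because its coefficients in $F_1$ are of exact order $1/|\omega|$. Suppose the infimum were zero. Then there would be a sequence with $\hat g(z)=1$, $F_1(g)<0$, and $F_0(g)\to0$. A subsequence would converge in $L^2$ to a nonzero multiple of $e^{-i\kappa\psi}$ with $F_1$ finite, a contradiction.

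Thus $Q_\Tri(v)+\tan^2\!\alpha\;Q_\Tri(w)$ is positive definite on $\Kcal_{h'}$, hence coercive, for $0<\alpha<\pi\tau_k/2$. It takes negative values for $\pi\tau_k/2<\alpha<\pi/2$. By \ref{L:pot} the point $(\alpha,h')$ is, for large $m$, stable in the first case and unstable in the second. We conclude by \ref{L:line}.ii.
\end{proof}

\section{The limit $k\to\infty$}

\subsection*{The core and the sheets}

In this section we consider a sequence of pairs $m\ge k$ with $k\to\infty$, so that $\sigma\to0$. We pass to subsequences freely and assume $\rho\to\rho_\infty\in[0,\pi/4]$. Until \ref{C:large} the arguments do not use $m\ge k$. Each statement thus has a mirror image, obtained by exchanging $(t,\rho,\theta,h,\Gamma_1)$ with $(\pi/2-t,\pi/2-\rho,\varphi,h',\Gamma_2)$.

For $t\le t_0$ we define
\[
\ell:=\frac1{\cos\rho}\log\frac{\tan(t_0/2)}{\tan(t/2)},\qquad \psi:=\frac\varphi{\cos\rho}\in[0,\sigma],\qquad W:=\frac{\cos t}{\cos\rho}.
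\]
Then $dt^2+\sin^2t\,d\varphi^2=\cos^2\!\rho\,\sin^2t\,(d\ell^2+d\psi^2)$ and $dW/d\ell=\sin^2t=1-W^2\cos^2\rho$. By \ref{L:level} we have $W(0)\to1$, and for $R>0$ the functions $(\ell,\psi)$ are coordinates on the \emph{sheet} $S_R:=T\cap\{\ell\ge R\sigma\}$. We denote its mirror image by $S_R'$, and we call the rest of $T$ the \emph{core}. We set
\[
J:=J_{12}/\cos\rho,\qquad J':=J_{43}/\sin\rho .
\]

\begin{lemma}[Geometry for large $k$]\label{L:geo}
After rescaling by $1/\delta$ about $\OO$, the surfaces $T$ converge smoothly on compact sets to a minimal surface $T_\infty\subset[0,1]^2\times\R$. The limit of $J$ is positive off $\Gamma_1$ and vanishes to exactly first order along $\Gamma_1\setminus\{\OO\}$. For each $\eps>0$ there is $R$ such that eventually
\[
|\nu-e_\theta|\le\eps\ \text{ on }S_R,\qquad\int_{S_R}|A|^2\le\eps^2 .
\]
The mirror statements hold as well.
\end{lemma}

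\begin{proof}
By \ref{L:level}, $h\cos t/\delta$ and $h'\sin t/\delta$ tend to $1$ wherever $|t-t_0|/\delta$ is bounded. The domains $M\cap\{0<\theta<2h\}$ and $M\cap\{0<\varphi<2h'\}$ are stable, because $J_{12}$ and $J_{43}$ respectively have no zeros on them. The disc $D$ is stable too. A point of $T$ with $|t-t_0|/\delta$ bounded lies in one of these three domains, at distance at least $\delta/3$ from its boundary. Schoen's estimate \cite{Schoen} gives $|A|\le C/\delta$ there, with $C$ absolute. The level curves there have length at most $(2+o(1))\delta$ and start on $\Gamma_0$. This gives the convergence.

Let $N$ be the normal of $T_\infty$, with components along the limits of $e_\theta,e_\varphi,e_t$. Then $J\to N_1\ge0$ and $J'\to-N_2\ge0$. By \eqref{GB} the total curvature of $T_\infty$ is finite, so its curvature tends to zero at infinity. Far down, $N$ is therefore almost constant on each level curve. Such a curve joins $\Gamma_0$, where $N_3=0$, to $\Gamma_2$, where $N_2=0$. Hence $N\to(1,0,0)$ at the lower end, and the geodesic curvature of the level curves tends to zero. The claims on the limit of $J$ now follow from the strong maximum principle and the Hopf lemma.

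For large $R$ it follows that $\nu_2$ is eventually close to $1$ on the curve $\ell=R\sigma$. On $S_R$ we have $\Delta\nu_2=-|A|^2\nu_2\le0$. We also have $\partial_\eta\nu_2=0$ on $\Gamma_2$ and $\partial_\eta\nu_2=s\dot\gamma\sin t\ge0$ on $\Gamma_0$. So $\nu_2$ attains its minimum over $S_R$ on that curve, which gives the first estimate.

Finally $S_R$ is a triangle with angles $h',\pi/2,\pi/2$ and two geodesic sides. The Gauss--Bonnet theorem gives $\frac12\int_{S_R}|A|^2=|S_R|-h'+\int_{\ell=R\sigma}k_g$, and the second estimate follows.
\end{proof}

From now on $R$ is chosen in terms of $\eps$ as in the lemma. Constants in $O(\cdot)$ are independent of $\eps$ and $R$, while $o(\cdot)$ refers to the limit along the sequence with $R$ fixed. On $S_R$ the metric is conformal to $d\ell^2+d\psi^2$ up to a factor $1+O(\eps)$, and
\begin{equation}\label{sheet}
J=(1+O(\eps))W,\qquad J'=O(\eps),\qquad \gamma=O(\eps)\text{ on }\Gamma_0\cap S_R .
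\end{equation}
In particular $d\gamma$ concentrates at $t=\rho_\infty$, so by \ref{L:edge}
\begin{equation}\label{muJ}
\mu(J_{13})=h\sin\rho+h'\cos\rho+o(\sigma)=\sigma+o(\sigma).
\end{equation}

\subsection*{The limit form}

For $\lambda\in[0,1]$ let $W_\lambda$ solve $\dot W_\lambda=1-\lambda^2W_\lambda^2$ with $W_\lambda(0)=1$. Thus $W\to W_{\cos\rho_\infty}$ locally uniformly in $\ell$. For $y\ge0$ let
\[
E_\lambda(y):=\inf\int_0^\infty W_\lambda^2\,(\dot f^2+y^2f^2)\,d\ell ,
\]
the infimum being over compactly supported Lipschitz functions with $f(0)=1$. For $y>0$ it is the same as the minimum over all functions of finite energy with $f(0)=1$. Direct substitution shows that the Euler--Lagrange equation is solved by $f=e^{-y\ell}(y+\lambda^2W_\lambda)/\big((y+\lambda^2)W_\lambda\big)$, and the minimum is $-\dot f(0)$. Therefore
\begin{equation}\label{E}
E_\lambda(y)=\frac{y(y+1)}{y+\lambda^2}\quad\text{for }y>0,\qquad E_\lambda(y)\le y+1\quad\text{for }y\ge0 .
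\end{equation}

\begin{prop}[Reduction to two variables]\label{P:lim}
Suppose that $(p,q)/\sigma\to(\bar p,\bar q)\in[0,\infty)^2$ along the sequence, and let
\[
\Ecal(\xi,\zeta):=E_{\cos\rho_\infty}(\bar q)\,\xi^2+E_{\sin\rho_\infty}(\bar p)\,\zeta^2-(\bar p\xi+\bar q\zeta)^2 .
\]
(i) If $\Ecal$ takes a negative value, then $(p,q)$ is eventually unstable.
\\ (ii) If $\bar p,\bar q>0$ and $\Ecal$ is positive definite, then $(p,q)$ is eventually stable.
\end{prop}

\begin{proof}[Proof of (i)]
Let $\Ecal(\xi,\zeta)<0$. Choose a compactly supported Lipschitz function $f(\ell)$ with $f(0)=\xi$ which nearly attains $E_{\cos\rho_\infty}(\bar q)\xi^2$, and extend it to $T$ by the constant $\xi$. Let $g$ be the mirror function, with value $\zeta$. We set
\[
u_2=Jf,\qquad u_3=J'g,\qquad u_4=\frac{\varphi}{h'}\,qu_2+\frac\theta h\,pu_3 .
\]
By \ref{L:Q}.ii and \eqref{sheet}, $Q(u_2)=\sigma\big(\int W^2\dot f^2d\ell+O(\eps)+o(1)\big)$.

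The support of $u_2$ has area $O(\sigma\cos^2\rho)$, and on it $\cos t=O(\cos\rho)$. Since $|\nabla J_{12}|\le2+2|A|\cos t$, we get $\|\nabla u_2\|_{L^2}=O(1)$, and similarly for $u_3$. So, up to $O(\sigma)$ in $L^2$,
\[
\nabla u_4=\frac{qu_2}{h'}\nabla\varphi+\frac{pu_3}h\nabla\theta .
\]
The square of the first term has integral $\sigma\big(\bar q^2\int W^2f^2d\ell+O(\eps)+o(1)\big)$ over $S_R$, and $o(\sigma)$ over the core. Its integral over $S_R'$ is $O(\eps^2\sigma)$, because there $u_2=O(\eps)$ and
\[
\int_{S_R'}|\nabla\varphi|^2\le C\int_{t_0}^{\pi/2}\frac{h\cos t}{\sin^2t}\,dt=O(\sigma\cos^2\rho).
\]
The second term is the mirror image of the first. Since $Q(u_4)\le\int|\nabla u_4|^2$, the quantity $\sigma^{-1}\sum_{j\ge2}Q(u_j)$ exceeds the first two terms of $\Ecal(\xi,\zeta)$ by an arbitrarily small amount at most.

It remains to choose $u_1$. The functions $u_2$ and $u_3$ are bounded, and on $\Gamma_0$ in the core they equal $\xi\cos\gamma+o(1)$ and $\zeta\sin\gamma+o(1)$. So by \eqref{sheet} and \eqref{muJ}
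\[
\Lambda:=\mu(pu_2+qu_3)/\mu(J_{13})=\bar p\xi+\bar q\zeta+O(\eps)+o(1).
\]
The function $\tilde J=(sc'/c)\,\nu_2\sin t-(cs'/c')\,\nu_4\cos t$ equals $J_{13}$ on $\Gamma_0$, and $\|\nabla\tilde J\|_{L^2}=O(\sigma)$. Let $v=pu_2+qu_3-\Lambda\tilde J$ and $u_1=\Lambda J_{13}+v$. Then \eqref{bcpq} holds and $\mu(v)=0$, so
\[
Q(u_1)=-\Lambda^2\mu(J_{13})+Q(v)\le-\Lambda^2\sigma+o(\sigma).
\]
For $\eps$ small we thus have $Q(U)<0$ eventually.
\end{proof}

\begin{proof}[Proof of (ii)]
Suppose that along a subsequence there are admissible $U$ with $Q(U)<0$. Let $f=u_2/J$ and $g=u_3/J'$. Let $\xi$ and $\zeta$ be the means of $f$ and $g$ over a fixed ball in the interior of the rescaled core, and let $P=\sigma^{-1}\sum_{j\ge2}Q(u_j)$.

If $\xi=\zeta=P=0$, then $u_2=u_3=u_4=0$ and $u_1=0$ on $\Gamma_0$, contradicting \ref{L:Q}.i. So we may normalize by $\xi^2+\zeta^2+P=1$, and we may assume that $\xi,\zeta,P$ converge. We use the same letters for the limits.

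\emph{Step 1: The core.} We have $\int J^2|\nabla f|^2\le\sigma\to0$. By \ref{L:geo} and the Poincar\'e inequality, $f\to\xi$ in $H^1$ on compact subsets of $T_\infty\setminus\Gamma_1$. Likewise $g\to\zeta$ on compact subsets of $T_\infty\setminus\Gamma_2$.

\emph{Step 2: The function $u_3$ on $S_R$.} Let $\chi_R$ be the piecewise linear function of $\ell$ which increases from $0$ at $R\sigma$ to $1$ at $(R+1)\sigma$. Fix $R_0$ corresponding to a small fixed value of $\eps$, and assume $R\ge R_0+1$. On the support of $\nabla\chi_{R_0}$ the function $J'$ is comparable to $\psi/\sigma$. Step 1 and the elementary inequality
\[
\int_0^1y^2g^2\,dy\le C\int_0^1y^2\dot g^2\,dy+C\int_{1/2}^1g^2\,dy
\]
give $\int|\nabla\chi_{R_0}|^2u_3^2=O(1)$. Hence $Q(\chi_{R_0}u_3)=\int J'^2|\nabla(\chi_{R_0}g)|^2=O(1)$.

The function $\chi_{R_0}u_3$ also vanishes on $\Gamma_1$, so the same quantity equals $\int J^2|\nabla G|^2$, where $G:=\chi_{R_0}u_3/J$. Since $G=0$ at $\psi=0$, integration in $\psi$ gives
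\begin{equation}\label{wrong}
\iint W^2|\nabla G|^2=O(1),\qquad\iint W^2G^2=O(\sigma^2),\qquad\int_{\Gamma_0\cap S_R}u_3^2\,d\ell=O(\sigma).
\end{equation}
Here and below, double integrals are taken over $S_R$ in the metric $d\ell^2+d\psi^2$.

\emph{Step 3: The positive terms.} We represent $Q(u_4)$ as in \ref{L:Q}.ii, using the Jacobi field $J+J'$. Since $u_4=0$ at $\psi=0$, the contribution of $S_R$ is at least
\[
\frac{1-O(\eps)}\sigma\int_{\Gamma_0\cap S_R}(qu_2+pu_3)^2d\ell .
\]
With \eqref{wrong} this shows first that $\int_{\Gamma_0\cap S_R}u_2^2\,d\ell=O(1)$. It then shows that the contribution is at least $\sigma\big(\bar q^2\int u_2^2\,d\ell-O(\eps)-o(1)\big)$.

Let $\bar f(\ell)$ be the mean of $f$ in $\psi$. Then
\[
\iint W^2|\nabla f|^2\ge\sigma\int W^2(\partial_\ell\bar f)^2d\ell,\qquad
\int W^2(f|_{\Gamma_0}-\bar f)^2d\ell=O(\sigma^2),
\]
and $\bar f(R\sigma)\to\xi$ by Step 1. By weak lower semicontinuity, $S_R$ contributes at least $E_{\cos\rho_\infty}(\bar q)\xi^2-O(\eps)$ to the limit $P$. Adding the mirror estimate and letting $\eps\to0$, we obtain
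\begin{equation}\label{Plow}
P\ge E_{\cos\rho_\infty}(\bar q)\,\xi^2+E_{\sin\rho_\infty}(\bar p)\,\zeta^2 .
\end{equation}

\emph{Step 4: The negative term.} On $S_R$ we have $u_2=Jf$ and $u_3=JG$. Let $F$ be $f$ or $G$. Steps 1--3 and $0\le dW/d\ell\le1$ give $\|\nabla(\chi_RWF)\|_{L^2}=O(1)$. On $\Gamma_0$ we have $J\,d\gamma=-W\,d\nu_4/c'$, and on $\Gamma_2$ we have $\nu_4=0$. So Stokes' theorem and \ref{L:geo} give
\[
\Big|\int_{\Gamma_0}\chi_RJF\,d\gamma\Big|=\frac1{c'}\Big|\int_{S_R}d(\chi_RWF)\wedge d\nu_4\Big|=O(\eps).
\]
The mirror estimate holds on $S_R'$, and the rest of $\Gamma_0$ is controlled by Step 1. Therefore
\[
\int_{\Gamma_0}u_2\,d\gamma=\xi+O(\eps)+o(1),\qquad\int_{\Gamma_0}u_3\,d\gamma=\zeta+O(\eps)+o(1).
\]
The same steps give $\int_{\Gamma_0}(u_2^2+u_3^2)\,dt=O(1)$, and $ss'\to0$. By \eqref{bcpq} we conclude that $\mu(u_1)/\sigma\to\bar p\xi+\bar q\zeta$.

Now $Q(U)<0$, \ref{L:Q}.iii, and \eqref{muJ} give $P\le(\bar p\xi+\bar q\zeta)^2$. Together with \eqref{Plow} this yields $\Ecal(\xi,\zeta)\le0$. Hence $\xi=\zeta=P=0$, contradicting the normalization.
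\end{proof}

\begin{cor}[Large $k$]\label{C:large}
There is $k_0$ such that \eqref{formula} holds for all $m\ge k\ge k_0$. Moreover \eqref{asymp} holds.
\end{cor}

\begin{proof}
It suffices to argue along sequences as above. By \eqref{E}, $\Ecal$ is negative at $(\xi,\zeta)=(\frac{\bar p}{\bar q+1},\frac{\bar q}{\bar p+1})$ whenever
\[
\frac{\bar p^2}{\bar q+1}+\frac{\bar q^2}{\bar p+1}>1 .
\]
This inequality holds if $\bar p^2+\bar q^2=4$. It also holds if $\bar q\ge\sqrt2$: for $\bar p<1$ the second term exceeds $1$, and for $\bar p\ge1$ the product of the two terms exceeds $1/4$.

By \ref{P:lim}.i and \ref{L:ray}.i, for large $k$ all points with $p^2+q^2\ge4\sigma^2$ are unstable. At the remaining points $(p,q)=(\alpha,\beta)+o(\sigma)$. Those with $\beta=2h'$ then have $\bar q=2\cos\rho_\infty\ge\sqrt2$, so they are unstable too. Thus \ref{P:red} applies.

Now consider $(\alpha,\beta)=(y\sigma,h')$ with $y>0$ fixed, and write $\rho$ for $\rho_\infty$. Then $\bar p=y$, $\bar q=\cos\rho$, and $E_{\cos\rho}(\bar q)=1$. So
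\[
\det\Ecal=\frac{y(y+1)(1-y^2)}{y+\sin^2\rho}-\cos^2\rho=\frac{(y^2-\sin^2\rho)(\cos^2\rho-y-y^2)}{y+\sin^2\rho}.
\]
Since $\Ecal$ is a positive definite form minus a square, it is positive definite exactly when this determinant is positive. Let $y^*=\frac12(\sqrt{1+4\cos^2\rho}-1)>0$. By \ref{P:lim} the point is eventually stable if $\sin\rho<y<y^*$, and eventually unstable if $y>\max\{\sin\rho,y^*\}$. By \ref{L:line}.ii and $a^*\ge1$ we conclude that $a^*h/\sigma\to\max\{\sin\rho,y^*\}$. Since $h/\sigma=k/\sqrt{m^2+k^2}$, this is \eqref{asymp}.
\end{proof}

\section{The index and nullity}

\begin{theorem}\label{Mtheorem}
Let $m\ge k\ge3$, let $M=\xi_{m-1,k-1}$, and let $a^*\in[1,m)$ be as in \ref{D:a}.
\\ (i) We have $\ind M\le2mk-1-4\lfloor a^*\rfloor\le2mk-5$ and $\ind M+\nul M\le2mk+1$.
\\ (ii) If $m=k$, then $a^*=1$, $\ind M=2m^2-5$, and $\nul M=6$.
\\ (iii) For all pairs with $k=3$ or $m=k$, and for all but finitely many of the others,
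\[
\ind M=2mk-1-4\lfloor a^*\rfloor .
\]
For the same pairs $\nul M=10$ if $a^*$ is an integer greater than $1$, and $\nul M=6$ otherwise.
\\ (iv) As $k\to\infty$, \eqref{asymp} holds uniformly in $m\ge k$. For fixed $k$ we have $a^*/m\to\tau_k\in(0,1)$ as $m\to\infty$, where $\tau_k$ is given by \eqref{tau}.
\end{theorem}

\begin{proof}
(i) follows from \ref{P:red} and \ref{C:count}, and (ii) from \ref{P:diag} and \ref{C:count}. For (iii) we use \ref{P:red} when $k=3$, (ii) when $m=k$, \ref{C:large} when $k\ge k_0$, and \ref{P:b2} for each of the finitely many remaining values of $k$. (iv) is contained in \ref{C:large} and \ref{P:tau}.
\end{proof}

\begin{cor}[Comparable $m$ and $k$]\label{C:ratio}
Let $r\ge1$ and $a(r):=\frac12\big(\sqrt{5r^2+1}-\sqrt{r^2+1}\big)$, and suppose that $a(r)\notin\{2,3,\dots\}$. If $m\ge k$, $k$ is large, and $m/k$ is close to $r$, then
\[
\ind\xi_{m-1,k-1}=2mk-1-4\max\{1,\lfloor a(r)\rfloor\},\qquad\nul\xi_{m-1,k-1}=6 .
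\]
In particular the index is $2mk-5$ and the nullity is $6$ for all large $k$ and all $m$ with $k\le m\le3.3k$.
\end{cor}

\begin{proof}
This follows from \ref{Mtheorem}.iii,iv. The function $a(r)$ is increasing, and it equals $2$ at $r=\sqrt{6+2\sqrt6}>3.3$.
\end{proof}

\begin{remark}[Isolatedness]
Whenever the nullity is $6$, every Jacobi field is induced by a Killing field. The compactness argument at the end of \cite[Section 6]{KW1} then shows that the surface is $C^1$-isolated up to congruence. This applies to every $\xi_{m-1,m-1}$ with $m\ge3$ and to the surfaces in \ref{C:ratio}.
\end{remark}

\end{document}
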